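# Ginibre universality for bi-invariant ensembles of random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study real and complex random matrices with arbitrary prescribed singular values and Haar distributed singular vectors. The induced Ginibre and Feinberg–Zee ensembles are mixtures of such matrices. We find necessary and sufficient conditions for the eigenvalue correlation functions, on the natural local scale, to converge to those of the Ginibre ensemble. The result covers the bulk and both edges of the eigenvalue ring and, for real matrices, points on and off the real line. In particular, if the singular values have any limiting distribution other than a point mass, Ginibre correlations hold throughout the open ring. The density of real eigenvalues is then $\sqrt{N\rho/2}$, where $\rho$ is the limiting density in the plane.

## 1. Introduction

The local eigenvalue statistics of Gaussian non-Hermitian matrices are determinantal in the complex case [1] and Pfaffian in the real case [2, 3]. The same statistics are now known to govern matrices with independent entries [4–7].

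A second natural generalisation of the Ginibre ensemble gives up independence but keeps the invariance under left and right multiplication by unitary or orthogonal matrices. Feinberg and Zee [8] found that the eigenvalues of such *bi-invariant* matrices fill a single ring. The limiting density is that of Haagerup and Larsen [9, 10], and convergence to it was proved by Guionnet, Krishnapur and Zeitouni [11]. For bounded singular values, Bao, Erdős and Schnelli [12] extended this law to all scales above the eigenvalue spacing.

Less is known at the scale of the spacing itself. Fischmann, Bruzda, Khoruzhenko, Sommers and Życzkowski [13] solved the real and complex induced Ginibre ensembles and found Ginibre correlations in the bulk and at both edges. They pointed out that the correlation functions of the general Feinberg–Zee model were unknown. Other exactly solvable cases include truncations of Haar matrices [14, 15] and products of Ginibre matrices [16, 17]. For general complex bi-invariant matrices, Wei and Fyodorov [18] computed the mean density and Bogomolny [19] derived its edge profile. Kieburg and Kösters [20] expressed the joint eigenvalue density at finite $N$ through the Harish transform. We know of no limit theorem for the higher correlation functions with general singular values.

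In this work we prove such a theorem for real and complex matrices, with no regularity, boundedness or invertibility assumption, and we show that its hypotheses are necessary. It extends the bulk and edge universality of [13], for correlation functions integrated against test functions, from one potential to all bi-invariant ensembles. For these ensembles it also proves the square-root law for real eigenvalues predicted by Tarnowski [21], and supplies the constant left open there.

The proof expresses the correlation functions through the diagonal blocks of the QR decomposition. For complex matrices this is a reformulation of the approach of [20], in the spirit of Kostlan [22]. For real matrices the formula gives signed correlation functions. We remove the signs using the spin variables of Tribe and Zaboronski [23], which were also used by Osman [7].

Section 2 states the main theorem and Section 3 treats the QR decomposition. Sections 4 and 5 prove convergence for complex and real matrices, and Section 6 proves the converse. Applications are given in Section 7. Two longer computations are placed in the appendices.

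## 2. The local scale and the main theorem

Let $\beta=1$ for real and $\beta=2$ for complex matrices, and put $d=2/\beta$. Consider
$$A=U_1\,\mathrm{diag}(\sqrt{a_1},\dots,\sqrt{a_N})\,U_2 ,$$
where $U_1,U_2$ are independent Haar matrices in $O(N)$ or $U(N)$. The numbers $a_i\ge0$ are not all equal and may depend on $N$ in any way. Their mean is $\bar a$.

For $\tau>0$ set
$$p_i=\frac{\tau a_i}{1+\tau a_i},\qquad x=\sum_i p_i,\qquad \kappa=\sum_i p_i(1-p_i),\qquad v=\sum_i\Big(p_i-\frac xN\Big)^2,$$
$$r^2=\frac{x}{\tau(N-x)},\qquad \delta^2=\frac1\kappa-\frac1{\kappa+v}. \tag{1}$$
Direct calculation gives
$$\kappa+v=\frac{x(N-x)}N,\qquad \frac{dx}{d\log\tau}=\kappa,\qquad \frac{d\log r^2}{dx}=-\delta^2 . \tag{2}$$
As $\tau$ increases, $r$ decreases from $r_{\rm out}=\bar a^{1/2}$ to $r_{\rm in}=(N^{-1}\sum a_i^{-1})^{-1/2}$. This parametrises the Haagerup–Larsen law, with $x$ the predicted number of eigenvalues outside radius $r$. At $\tau=0$ we use the limiting values
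$$r=r_{\rm out},\qquad \delta^2=\sum(a_i-\bar a)^2\Big/\Big(\sum a_i\Big)^2 .$$

Choose a reference point $z_0=re^{i\phi}$ and rescale the eigenvalues as
$$\zeta_i=\frac{\lambda_i-z_0}{\delta z_0}.$$
Both $\tau$ and $\phi$ may depend on $N$. The reference point is of *complex type* if $\beta=2$, or if $\beta=1$ and $|\sin\phi|/\delta\to\infty$. It is of *real type* if $\beta=1$ and $\phi\in\{0,\pi\}$.

For complex type, the Ginibre bulk and edge processes are determinantal with kernel
$$\mathcal K(\zeta,\zeta')=\frac1\pi e^{\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2}\,\chi\Big(\frac{\zeta+\bar\zeta'}2\Big),\qquad 
\chi(\alpha)=\begin{cases}1&\text{(bulk)},\\ \frac12\operatorname{erfc}(\sqrt2\alpha)&\text{(edge)}.\end{cases} \tag{3}$$
For real type, they are the Pfaffian limits of the real Ginibre ensemble at a real bulk point and at the right real edge [3].

By convergence of the local statistics we mean convergence of $\mathbb E\sum f(\zeta_{i_1},\dots,\zeta_{i_k})$, summed over distinct indices, for all $k$ and all $f\in C_c(\mathbb C^k)$. The Ginibre processes are determined by their correlation functions, so this implies convergence in distribution. Their real points are simple, so real and non-real eigenvalues may also be counted separately.

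**Theorem 2.1.** *Let the reference point be of either type, and suppose that $\delta\to0$.*

*(a) Let $\tau>0$. The local statistics converge to the Ginibre bulk process if and only if*
$$\kappa\to\infty\quad\text{and}\quad v\to\infty . \tag{4}$$

*(b) Let $\tau=0$. The local statistics converge to the Ginibre edge process if and only if*
$$\frac{\max_i a_i^2}{\sum_i(a_i-\bar a)^2}\to0 . \tag{5}$$

*(c) If all $a_i>0$, then (b) holds at $r=r_{\rm in}$ for the points $-\zeta_i$, with $a_i^{-1}$ in place of $a_i$ in (5) and in the definition of $\delta$.*

Each of (4) and (5) itself implies $\delta\to0$, as shown in Appendix B.

We make three reductions. We rescale $A$ so that $r=1$. We use the coordinates $\lambda=z_0e^{\delta\zeta}$, which differ from those above by a map tending to the identity locally uniformly. Part (c) is then part (b) for $A^{-1}$. Finally, at fixed $N$ all the quantities in the theorem are continuous in $a=(a_1,\dots,a_N)$. By a diagonal argument over a countable dense family of test functions, we may assume that all $a_i>0$ and that $a$ avoids any given null set.

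## 3. The QR decomposition of bi-invariant matrices

Let $S_m$, $0\le m<N$, be the Schur complement of the leading $m\times m$ block of $A^\dagger A$. Its top left entry $X_m$ is the squared $(m+1)$-th diagonal entry in the QR decomposition of $A$. We call $X_m$ a *pivot*.

Let $W_m$ be the leading $d\times d$ block of $S_m$. Put $B_m=O_mW_m^{1/2}$, where the $O_m$ are further independent Haar matrices in $U(1)$ if $\beta=2$ and in $O(2)$ if $\beta=1$.

Let $J$ run over sets of $kd$ eigenvalues of $A$, closed under conjugation if $\beta=1$. Put
$$\epsilon(J)=1\quad(\beta=2),\qquad \epsilon(J)=\operatorname{sgn}\prod_{\lambda\in J,\ \lambda'\notin J}(\lambda'-\lambda)\quad(\beta=1).$$

**Lemma 3.1.** *For almost every $a$, and for the Ginibre ensemble, the following holds for every bounded symmetric $F$ with compact support away from zero:*
$$k!\,\mathbb E\sum_J\epsilon(J)F(J)=\sum_{m_1<\dots<m_k}\mathbb E\Big[F\Big(\bigcup_j\operatorname{spec}B_{m_j}\Big)\,\Omega\Big]. \tag{6}$$
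*The sum is over $0\le m_j\le N-d$ with $m_{j+1}\ge m_j+d$. With $e_j=N-d-m_j$, the weight is*
$$\Omega=\frac{|\det[\lambda_i^{e_j}]|^2}{\prod_j|\lambda_j|^{2e_j}}\quad(\beta=2),\qquad 
\Omega=\frac{\det[\lambda^{e_j},\lambda^{e_j+1}]}{\prod_j(\lambda_j'-\lambda_j)|\lambda_j\lambda_j'|^{e_j}}\quad(\beta=1).$$
*Here $B_{m_j}$ has eigenvalue $\lambda_j$, respectively eigenvalues $\lambda_j,\lambda_j'$. The rows of the last determinant are indexed by $\lambda=\lambda_1,\lambda_1',\dots,\lambda_k,\lambda_k'$.*

The proof is in Appendix A. The next two lemmas are proved in Appendix B. We write $r_x$ for the radius (1) as a function of $x\in[0,N]$.

**Lemma 3.2.** *If all $a_i>0$, then for all $m$, all $x$ and $0<\gamma\le1$,*
$$\mathbb P(X_m\ge r_x^2e^{5\gamma})\le e^{5-\gamma(m-x)},\qquad \mathbb P(X_m\le r_x^2e^{-5\gamma})\le e^{5-\gamma(x-m)} .$$

Let $x_*$ be the value of $x$ at the reference point, and set
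$$t_m=(m-x_*)\delta,\qquad Y_m=\delta^{-1}\log X_m .$$
Let $T=\mathbb R$ in the bulk and $T=(0,\infty)$ at the edge, where $x_*=0$.

**Lemma 3.3.** *Under (4) or (5), the points $t_m$ asymptotically fill $T$, and the following hold.*

*(G1) Uniformly for $t_m$ and $t_m+s$ in compact subsets of $T$,*
$$\mathbb E\,e^{-sY_m/d}=\exp\frac{(t_m+s)^2-t_m^2}{2d}+o(1).$$

*(G2) For all $K,\Lambda>0$ there is $C$ such that, for large $N$ and all $m$,*
$$\mathbb P(Y_m\ge-K)\le Ce^{-\Lambda t_m},\qquad \mathbb P(Y_m\le K)\le Ce^{\Lambda t_m}.$$

The Ginibre ensemble also satisfies (G1) and (G2), with $x_*=N/2$ or $x_*=0$ and $\delta=(N-x_*)^{-1/2}$. Indeed, its normalised pivot $X_m$ is $d\delta^2$ times a Gamma variable of shape $(N-m)/d$. Stirling's formula gives (G1), and Markov's inequality for $X_m^{\pm\Lambda'/\delta}$, with $\Lambda'$ large, gives (G2).

Sections 4 and 5 use only bi-invariance, (6), (G1) and (G2). Although (G1) concerns one pivot at a time, it forces asymptotic independence.

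**Lemma 3.4.** *Assume (G1), and let $t_{m_j}\to t_j\in T$ with $t_1<\dots<t_k$. Then the matrices $(W_{m_j}-1)/\delta$ converge jointly in distribution to $-t_j+Z_j$, with independent $Z_j$. For $d=1$, $Z_j$ is standard normal. For $d=2$, it is a GOE matrix with diagonal variance $2$ and off-diagonal variance $1$.*

*Proof.* Let $\mathcal F_m$ be generated by the leading $m\times m$ block of $A^\dagger A$. Given $\mathcal F_m$, the law of $S_m$ is invariant under conjugation by $O(N-m)$ or $U(N-m)$.

For a positive definite $L\times L$ matrix $S$, the Gaussian integral in polar coordinates gives $(\det S)^{-1/d}=\int\langle u,Su\rangle^{-L/d}du$, where $du$ is the uniform measure on the sphere. Applying this to the leading $L\times L$ block of $S_m$ gives
$$\mathbb E[X_m^{-L/d}\mid\mathcal F_m]=\mathbb E[e^{\xi}\mid\mathcal F_m],\qquad \xi=-\frac\delta d\sum_{j=m}^{m+L-1}Y_j . \tag{7}$$

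Let $t_m\to t\in T$ and $L\delta\to s>0$, and put $\xi_0=((t+s)^2-t^2)/2d$. By (7) and (G1), $\mathbb Ee^\xi\to e^{\xi_0}$. Also (G1) gives $\mathbb EY_j=-t_j+o(1)$, so $\mathbb E\xi\to\xi_0$. Hence
$$\mathbb E\big[e^{\xi-\xi_0}-1-(\xi-\xi_0)\big]\to0 .$$
The integrand is non-negative and bounded away from zero outside any neighbourhood of $\xi_0$. Thus $\xi\to\xi_0$ in probability, and $e^\xi\to e^{\xi_0}$ in $L^1$ by Scheffé's lemma.

By (7), the conditional Laplace transform of $Y_m$ given $\mathcal F_m$ converges in probability, at every positive argument, to that of $\mathcal N(-t,d)$. Convergence of Laplace transforms on an open interval to that of a probability law implies weak convergence [24]. Passing to almost surely convergent subsequences, we see that the conditional law of $Y_m$ converges in probability to $\mathcal N(-t,d)$.

Now let $d=2$ and $W=W_m$. Applying the last statement to $m$ and $m+1$ shows that, given $\mathcal F_m$, the variables $Y_m,Y_{m+1}$ are asymptotically independent normals. Each of $W_{11}$, $W_{22}$ and $\frac12(W_{11}+W_{22})+W_{12}$ is distributed as $X_m$. So $W=1+O(\delta)$ in probability, and
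$$W_{22}=X_{m+1}+W_{12}^2/W_{11}=X_{m+1}+O(\delta^2).$$
By conjugation invariance, any linear functional of $W$ has the conditional law of a linear combination of $W_{11}$ and $W_{22}$. The conditional law of $(W-1)/\delta$ therefore converges to that of $-t+Z$.

Finally, $W_{m_j}$ is $\mathcal F_{m_{j+1}}$-measurable. Successive conditioning gives the joint limit. ∎

## 4. Complex ensembles

Let $\beta=2$ and write the eigenvalue of $B_{m_j}$ as $z_0e^{\delta\zeta_j}$. Then $\operatorname{Re}\zeta_j=Y_{m_j}/2$. The imaginary parts are independent of each other and of the pivots, with density $\delta/2\pi$. Writing $t_j$ for $t_{m_j}$, we have
$$\Omega=\big|\det[e^{-t_j\zeta_i}]\big|^2\prod_je^{-2t_j\operatorname{Re}\zeta_j}. \tag{8}$$

Let $F$ be continuous and compactly supported in the variables $\zeta_j$. On its support, $\Omega\le Ce^{C\sum|t_j|}$. By Hölder's inequality and (G2), the probability of that support is at most
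$$C\delta^k\prod_j\mathbb P(|Y_{m_j}|\le K)^{1/k}\le C'\delta^ke^{-\Lambda\sum|t_j|/k}, \tag{9}$$
where $\Lambda$ is as large as we please. Thus (6) is a Riemann sum of mesh $\delta$ in the variables $t_j$, to which dominated convergence applies.

By Lemma 3.4, $\operatorname{Re}\zeta_j$ has limiting law $\mathcal N(-t_j/2,1/4)$. The limiting correlation function is therefore
$$\int_{\substack{t_1<\dots<t_k\\ t_j\in T}}\big|\det[e^{-t_j\zeta_i}]\big|^2\prod_j\frac{e^{-2(\operatorname{Re}\zeta_j)^2-t_j^2/2}}{\pi\sqrt{2\pi}}\,dt_j .$$
By Andréief's identity this equals
$$\det\left[\frac{e^{-(\operatorname{Re}\zeta_i)^2-(\operatorname{Re}\zeta_j)^2}}{\pi\sqrt{2\pi}}\int_Te^{-t(\zeta_i+\bar\zeta_j)-t^2/2}\,dt\right]_{i,j=1}^k .$$
Evaluating the integral gives the kernel (3), up to conjugation by the phases $e^{i\operatorname{Re}\zeta\operatorname{Im}\zeta}$. This proves sufficiency in Theorem 2.1 for complex matrices.

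## 5. Real ensembles

Let $\beta=1$, and denote the singular values of $B_m$ by $e^{\delta(\alpha\pm\eta)}$. Then $\alpha=(Y_m+Y_{m+1})/4$. By Lemma 3.4, the limits of $\alpha$ and $\eta$ are independent, with
$$\alpha\sim\mathcal N(-t/2,\,1/4),\qquad \mathbb P(\eta^2>u)=e^{-2u}. \tag{10}$$

If $O_m$ is a reflection, $B_m$ has real eigenvalues of opposite signs. Such blocks do not contribute near $z_0$. Otherwise $O_m$ is a rotation by an angle $\theta$, which carries the measure $d\theta/4\pi$. The eigenvalues are then $e^{\delta(\alpha\pm\omega)}$, where
$$\cosh\delta\omega=\cosh\delta\eta\,\cos\theta . \tag{11}$$
In particular, given $W_m$, the argument $\psi\in(0,\pi)$ of a non-real eigenvalue has density
$$\frac1{2\pi}\,\frac{\sin\psi}{\sqrt{\sin^2\psi+\sinh^2\delta\eta}}\le\frac1{2\pi}. \tag{12}$$

### 5.1. Away from the real line

We may take $0<\phi<\pi$. Let $J$ consist of $k$ eigenvalues near $z_0$ and their conjugates, so that $\epsilon(J)=1$.

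In $\Omega$, replace the columns $\lambda^{e_j},\lambda^{e_j+1}$ by $\lambda^{e_j}\ell(\lambda)$ and $\lambda^{e_j}(1-\ell(\lambda))$, where
$$\ell(\lambda)=\frac{\lambda-e^{-i\phi}}{2i\sin\phi}.$$
This replaces $\lambda_j'-\lambda_j$ in the denominator by $\ell(\lambda_j)-\ell(\lambda'_j)$. On the support of the test function, $\ell=1+o(1)$ near $z_0$ and $\ell=o(1)$ near $\bar z_0$. The determinant is thus asymptotically block diagonal, and $\Omega$ equals (8) up to an error $o(1)e^{C\sum|t_j|}$.

The bound (9) still holds, by (12) and (G2). By (10), the density (12) tends to $1/2\pi$ near $\phi$, and $\alpha$ has the same limit as $\operatorname{Re}\zeta$ in Section 4. The limiting correlation functions are therefore those of Section 4.

### 5.2. Signed correlation functions on the real line

Since $-A$ has the law of $A$, we may take $z_0=1$. The rescaled eigenvalues of the $j$-th block are $\zeta_j,\zeta'_j=\alpha_j\pm\omega_j$, with $\omega_j^2\in\mathbb R$.

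**Lemma 5.1.** *Let $F$ be bounded, compactly supported in the rescaled eigenvalues, and almost everywhere continuous as a function of $(\alpha_j,\omega_j^2)_{j\le k}$. Under (G1) and (G2), $\mathbb E\sum_J\epsilon(J)F(J)$ has a limit which depends only on $F$ and $T$.*

*Proof.* Subtracting columns in $\Omega$ gives
$$\Omega=\frac{\det\big[e^{-t_j\zeta},\ \delta^{-1}(e^{\delta\zeta}-1)e^{-t_j\zeta}\big]}{\prod_j\delta^{-1}(e^{\delta\zeta_j'}-e^{\delta\zeta_j})\,e^{-t_j(\zeta_j+\zeta_j')}} .$$
The numerator is entire and vanishes when $\zeta_j=\zeta_j'$. By Cauchy's estimates, $|\Omega|\le Ce^{C\sum|t_j|}$ on the support of $F$. Moreover, $\Omega$ converges locally uniformly to a function $\Omega_\infty$ of the $t_j,\zeta_j,\zeta_j'$ alone.

On that support, (11) confines each $\cos\theta_j$ to an interval of length $O(\delta^2)$, whatever $\eta_j$ is. The admissible angles thus have measure $O(\delta)$, and (9) holds again.

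Put $\theta_j=\delta\vartheta_j$. For bounded $\eta_j$, equation (11) keeps $\vartheta_j$ bounded and becomes $\omega_j^2=\eta_j^2-\vartheta_j^2$ in the limit. Lemma 3.4 and dominated convergence show that (6) tends to
$$\int_{\substack{t_1<\dots<t_k\\ t_j\in T}}\int_{\mathbb R^k}\mathbb E[F\,\Omega_\infty]\prod_j\frac{d\vartheta_j\,dt_j}{4\pi},$$
where the $(\alpha_j,\eta_j)$ are independent with laws (10). Discontinuities of $F$ do not matter, because the limiting measure of $(\alpha_j,\omega_j^2)$ is absolutely continuous. ∎

For $k=1$ we have $\Omega=1$, and the limiting density in $(\alpha,\omega^2)$ is bounded. The mass of real pairs with half-gap exceeding $\omega$ is, per unit of $\alpha$,
$$\frac{\chi(\alpha)}{2\pi}\int_{\mathbb R}e^{-2(\omega^2+\vartheta^2)}d\vartheta=\frac{\chi(\alpha)e^{-2\omega^2}}{2\sqrt{2\pi}} .$$
Hence the limiting signed density of real pairs $y<y'$ is
$$\frac{y'-y}{2\sqrt{2\pi}}\,e^{-(y'-y)^2/2}\,\chi\Big(\frac{y+y'}2\Big). \tag{13}$$

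### 5.3. Removing the signs

Let a rectangle symmetric about the real axis contain $n$ rescaled eigenvalues. Summing over the sets $J$ of size $2k$ inside it gives
$$\sum_J\epsilon(J)=\binom{\lfloor n/2\rfloor}{k}. \tag{14}$$
For real points alone, this is the value of the Gaussian binomial coefficient at $q=-1$. Each conjugate pair multiplies the generating function $\sum_J\epsilon(J)z^{|J|/2}$ by $1+z$, which gives the general case.

By Lemma 5.1, all moments of $n$ are bounded. The rescaled processes are therefore tight, and their correlation measures converge along any subsequence that converges in distribution. Let $\Xi$ be a subsequential limit.

Apply (14) with $k=1$ to a square of side $\varepsilon$ centred on the real axis. It corresponds to a region of area $O(\varepsilon^3)$ in $(\alpha,\omega^2)$. The probability that it contains two or more points is thus asymptotically $O(\varepsilon^3)$. Covering a segment by $O(1/\varepsilon)$ overlapping squares shows that the real points of $\Xi$ are simple. By conjugation symmetry they are limits of real eigenvalues.

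Let $\sigma(y)=\pm1$ change sign at every real point of $\Xi$, with an independent uniformly random overall sign. We consider only values of $y$ that are almost surely not points of $\Xi$. This excludes at most countably many values.

Let $\Phi=\sum f(\zeta_1,\dots,\zeta_j)$ be a sum over distinct points in the open upper half-plane, with $f$ continuous and compactly supported there. We also allow $\Phi=1$. For $y_0<\dots<y_{2l}$,
$$\Phi\prod_{i=1}^{2l}\frac{\sigma(y_{i-1})-\sigma(y_i)}2=(-1)^l\sum_J\epsilon(J)F(J). \tag{15}$$
Here $J$ consists of $j$ conjugate pairs and one real point from each interval $(y_{i-1},y_i)$, and $F$ is the symmetrisation of $f$. To verify (15), write each factor on the left as the sum of $\sigma(y-)$ over the real points $y$ in its interval.

By Lemma 5.1 and the moment bounds, the expectation of (15) is *universal*: it is the same for every subsequential limit of every sequence satisfying (G1) and (G2) with the given $T$.

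We claim that $\sigma(y)\to0$ weakly in $L^2$ as $y\to-\infty$. Let $\sigma_\infty$ be a weak limit along some sequence. Take $l=1$ and $\Phi=1$ in (15). Send first $y_0$ and then $y_1$ to $-\infty$ along that sequence. The expectation of the left side tends to $(\mathbb E\sigma_\infty^2-1)/4$. By (13), that of the right side tends to
$$-\int_0^\infty\frac{u^2e^{-u^2/2}}{2\sqrt{2\pi}}\,du=-\frac14 .$$
Hence $\sigma_\infty=0$, which proves the claim.

Letting $y_0\to-\infty$ in (15) now shows that
$$\mathbb E\Big[\Phi\,\sigma(y_1)\prod_{i=2}^{2l}\big(\sigma(y_{i-1})-\sigma(y_i)\big)\Big]$$
is universal. Since $\sigma^2=1$, the spin polynomial here is $\pm\sigma(y_1)\cdots\sigma(y_{2l})$ plus even products of lower degree. By induction on $l$, every $\mathbb E[\Phi\,\sigma(y_1)\cdots\sigma(y_{2l})]$ is universal.

Consequently $\mathbb E[\Phi\,1_E]$ is universal for each event $E$ that prescribes the parities of the numbers of real points in finitely many intervals. The real points are simple, so their number in an interval is the increasing limit of the number of odd cells in nested partitions. All correlation measures of $\Xi$ are therefore universal.

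The real Ginibre ensemble satisfies (G1) and (G2), so these measures are those of the Ginibre process. This completes the proof of sufficiency in Theorem 2.1.

## 6. Breakdown of universality

We now prove necessity, using only convergence of the one-point function. For $H\ge1$, let $n(I,H)$ be the expected number of rescaled eigenvalues with $\operatorname{Re}\zeta\in I$ and $\operatorname{Im}\zeta\in[H,H+1]$. By (6) with $k=1$,
$$n(I,H)=\sum_m\mathbb E\big[1\{\alpha_m\in I\}\,P_m\big],\qquad P_m\le\frac\delta{2\pi}. \tag{16}$$
For $\beta=2$ we put $\alpha_m=Y_m/2$ and $P_m=\delta/2\pi$. For $\beta=1$, $P_m$ is the integral of (12) over the corresponding arc.

Formulas (3), (10) and (12) also show that, on $\operatorname{Im}\zeta\ge1$, each Ginibre process has density between a positive multiple of $\chi(\operatorname{Re}\zeta)$ and $1/\pi$.

### 6.1. The bulk

If $\alpha_m\ge3$, then $Y_m\ge6$ or $Y_{m+1}\ge6$. Lemma 3.2 with $\gamma=\delta$ and (16) give
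$$n([3,3+L],1)\le C(x_*\delta+1),$$
with an absolute constant $C$. The Ginibre limit of the left side is unbounded in $L$, so $x_*\delta\to\infty$. The intervals $[-3-L,-3]$ give $(N-x_*)\delta\to\infty$ in the same way.

By (2), $(\kappa+v)\delta\to\infty$. Therefore
$$\frac1\kappa=\delta^2+\frac1{\kappa+v}\to0,\qquad v\Big(1+\frac v\kappa\Big)=(\kappa+v)^2\delta^2\to\infty .$$
This is (4).

### 6.2. The edge

Here $\bar a=1$. Since (16) is at most $N\delta/2\pi$, convergence to the edge process forces $N\delta\to\infty$.

Suppose that (5) fails. Then $\max a_i\ge cN\delta$ along a subsequence, for some $c\in(0,1)$. Fix $s\ge3/c$ and take $x=s/\delta$. By (B.5) and the sentences following it, $\tau\sim s/(N\delta)$. So the denominator $1+\tau\max a_i$ in (B.5) is eventually at least $3$, and
$$\log r_x^2\ge-(1-c^2/2)s\delta\qquad\text{for large }N .$$

Put $E=[-(1-c^2/2)s-5,\,5]$. Lemma 3.2, applied at $0$ and at $x$, gives
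$$\sum_{m\le x}\mathbb P(Y_m\notin E)\le C/\delta ,$$
with $C$ absolute. For $\beta=1$, recall that $W_{11}$, $W_{22}$ and $\frac12(W_{11}+W_{22})+W_{12}$ are each distributed as $X_m$. So on average at least $(s-C')/\delta$ blocks satisfy $2\alpha_m\in E$ and, if $\beta=1$, also $\eta_m\le C'(s+5)$. The constant $C'$ is again absolute.

For $H$ large, (12) gives $P_m\ge(1-c^2/4)\delta/2\pi$ for these blocks. Comparing (16) for $I=E/2$ with the upper bound $1/\pi$ on the limiting density, we obtain
$$(1-c^2/4)(s-C')\le(1-c^2/2)s+10 .$$
This is false for large $s$. Theorem 2.1 is proved. ∎

## 7. Feinberg–Zee ensembles and real eigenvalues

Let $\mu$ be a probability measure on $[0,\infty)$ that is not a point mass. Replacing $N^{-1}\sum_i$ by $\int d\mu$ in Section 2 defines radii $0\le r_{\rm in}<r_{\rm out}\le\infty$. It also defines the Haagerup–Larsen density $\rho=1/(\pi r^2N\delta^2)$ on the open ring between them.

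**Theorem 7.1.** *Let $a$ be independent of $U_1,U_2$, and let its empirical distribution converge weakly in probability to $\mu$. For every $z_0=re^{i\phi}$ in the open ring, the points*
$$e^{-i\phi}\sqrt{\pi N\rho(z_0)}\,(\lambda_i-z_0)$$
*converge in distribution to the Ginibre bulk process of the corresponding type.*

*Suppose also that the probability of leaving any fixed neighbourhood of $\mu$ decays faster than every power of $N$, as it does for deterministic $a$. Then the correlation functions converge as well. Moreover, for $\beta=1$ and any compact real interval $I$ in the open ring,*
$$\lim_{N\to\infty}\frac{\mathbb E\,\#\{\text{real eigenvalues in }I\}}{\sqrt N}=\int_I\sqrt{\rho(y)/2}\;dy . \tag{17}$$

*Proof.* First let $a$ be deterministic. The $p_i$ are bounded continuous functions of $a_i$, and the limiting radius is strictly monotone in $\tau$. So the value of $\tau$ corresponding to $|z_0|$ converges in $(0,\infty)$. The ratios $\kappa/N$ and $v/N$ have positive limits because $\mu$ is not a point mass. Theorem 2.1(a) therefore applies.

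It applies along every such sequence of $a$ and $z_0$. The convergence is thus uniform over shrinking neighbourhoods of $\mu$, and over $z_0\in I$. Conditioning on $a$ gives the first assertion. The second follows because the exceptional event contributes at most $CN^k$ times its probability to a $k$-point statistic.

The real points of the Ginibre bulk process have density $1/\sqrt{2\pi}$ [3]. Undoing the scaling and integrating over $z_0\in I$ gives (17). ∎

Both assertions apply to the induced Feinberg–Zee ensembles of [13], with density proportional to
$$(\det G^\dagger G)^{\beta L/2}\exp\big(-N\operatorname{Tr}V(G^\dagger G)\big).$$
Here $V$ is any non-constant polynomial with positive leading coefficient, $L\ge0$, and $L/N$ has a finite limit. The squared singular values obey a large deviation principle of speed $N^2$ about an atomless equilibrium measure [25, Section 5.5]. The induced Ginibre ensemble is the case of linear $V$.

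Theorem 2.1 also applies when the ring degenerates. For example, let $L$ of the $a_i$ equal $0$ and the rest equal $1$. The non-zero eigenvalues are then those of a truncated Haar matrix. Condition (5) reads $L(N-L)/N\to\infty$, so Ginibre edge statistics appear as soon as $L$ and $N-L$ diverge, however slowly. Bounded $L$ is the non-Ginibre regime found in [14, 15].

## 8. Concluding remarks

On the scale $\delta$, Ginibre statistics in bi-invariant ensembles are decided by two numbers in the bulk and by a Lindeberg-type condition at the edges. The argument uses no estimate on the smallest singular value of $A-z$.

Our convergence is against test functions and comes without a rate, whereas exactly solvable models such as those of [13] allow pointwise limits. We have not classified the limits that arise when (4) or (5) fails. The evolution operators of random quantum operations considered in [13] are not bi-invariant, so the description proposed there for their spectra lies outside our theorem.

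## Appendix A. Proof of Lemma 3.1

Let $A$ have a bounded bi-invariant density $p$, compactly supported in the invertible matrices. Fix block sizes $\mathbf n=(n_1,\dots,n_l)$ with sum $N$. Let $R$ be block upper triangular with diagonal blocks $D_1,\dots,D_l$. Write $\operatorname{Res}(D,D')=\prod(\lambda'-\lambda)$, the product running over the eigenvalues $\lambda$ of $D$ and $\lambda'$ of $D'$.

The block QR decomposition $A=UR$ and the block Schur decomposition $A=URU^\dagger$ have the standard Jacobians (cf. [26])
$$dA=c_{\mathbf n}\prod_j|\det D_j|^{\beta(N-n_1-\dots-n_j)}\,dU\,dR,\qquad dA=c_{\mathbf n}\prod_{i<j}|\operatorname{Res}(D_i,D_j)|^\beta\,dU\,dR .$$
Here $dU$ is normalised Haar measure. In the second formula, $A$ is counted once for each invariant flag of type $\mathbf n$.

The two products are the determinants of $Y\mapsto YR$ and $Y\mapsto YR-RY$, projected onto strictly block lower triangular matrices. The constant is therefore the same in both formulas, namely the volume of the flag manifold. Applying the first formula again inside each block gives $c_{\mathbf n}\prod_jc_{(1^{n_j})}=c_{(1^N)}$. So $c_{\mathbf n}$ is independent of the order of the blocks and is multiplicative under refinement.

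Define the Harish transform
$$g(D_1,\dots,D_l)=\int p(R)\prod_{i<j}dR_{ij}.$$
It depends only on the singular values of each block. Making one block triangular and integrating out its upper part gives the transform for the refined block sizes.

The transform is also symmetric in the blocks. For two blocks, take the adjoint of $R$ and reverse their order, which preserves the singular values. In general, apply this to two adjacent blocks, regarded as a refinement of a single block.

The QR formula shows that the diagonal blocks, multiplied on the left by independent Haar matrices, have joint density
$$c_{\mathbf n}\,g(D_1,\dots,D_l)\prod_j|\det D_j|^{\beta(N-n_1-\dots-n_j)}. \tag{A.1}$$

Now take $\mathbf n=(d,\dots,d,N')$ with $N'=N-kd$, and call the last block $A'$. For $\beta=1$, give each invariant flag the sign of $\mathcal R=\prod_{i<j}\operatorname{Res}(D_i,D_j)$. For $\beta=2$, give it the sign $+$.

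The flags whose first $k$ blocks have spectrum $J$ have total sign $k!\,\epsilon(J)$. This is clear for $\beta=2$. For $\beta=1$, they correspond to ordered splittings of $J$ into conjugate pairs and pairs of real points. Each has sign $\epsilon(J)(-1)^{\text{crossings}}$. The sum of $(-1)^{\text{crossings}}$ over all pairings of the real points is $1$.

Hence the left side of (6) is $c_{\mathbf n}\int F\mathcal Rg$ for $\beta=1$, and $c_{\mathbf n}\int F|\mathcal R|^2g$ for $\beta=2$. Laplace expansion of the $N\times N$ Vandermonde determinant gives
$$\mathcal R\,\prod_{j\le k}\Delta(D_j)=\sum_E\pm\det[\lambda^e]_{e\in E}\;s_\mu(A'). \tag{A.2}$$
Here $\Delta(D_j)$ is $1$ or $\lambda_j'-\lambda_j$, and $E$ runs over the subsets of $\{0,\dots,N-1\}$ of size $kd$. If the complement of $E$ is $f_1>\dots>f_{N'}$, the Schur polynomial $s_\mu$ has $\mu_i=f_i-(N'-i)$. This is the number of elements of $E$ below $f_i$.

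Let $b_i(\cdot)$ denote the QR diagonal entries. We use the classical integral representations of the zonal spherical functions [27, Chapter VII]:
$$\int_{U(N')}s_\mu(UA')\overline{s_{\mu'}(UA')}\,dU=\delta_{\mu\mu'}\int_{U(N')}\prod_i|b_i(A'U)|^{2\mu_i}\,dU,$$
$$\int_{O(N')}s_\mu(UA')\,dU=1\{\text{all }\mu_i\text{ even}\}\int_{O(N')}\prod_i|b_i(A'U)|^{\mu_i}\,dU .$$
For $\beta=1$, all $\mu_i$ are even exactly when $E$ is a disjoint union of pairs $\{e_j,e_j+1\}$. The sign in (A.2) is then positive. For $\beta=2$, only diagonal terms survive, and we write $E=\{e_1,\dots,e_k\}$.

In either case, the QR formula turns the integral over $A'$ into
$$c_{(1^{N'})}\int g(D_1,\dots,D_k,b_1,\dots,b_{N'})\prod_i|b_i|^{\beta f_i}\,db .$$
By the symmetry of $g$ and (A.1), this expression times $c_{\mathbf n}$ is the joint density of $B_{m_1},\dots,B_{m_k}$ divided by $\prod_j|\det D_j|^{\beta e_j}$. This proves (6) for the density $p$.

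Since $p$ is arbitrary, (6) holds for almost every $a$, as an identity of signed measures. Integrating over $a$ gives the Ginibre case. ∎

## Appendix B. Proofs of Lemmas 3.2 and 3.3

### B.1. The law of one pivot

Compare (A.1) for the block sizes $(m,1,N-m-1)$ and $(1,m,N-m-1)$. By the symmetry of $g$,
$$\mathbb Ef(X_m)=\mathbb E\big[f(X_0)\,X_0^{-(m+1)/d}(X_0X_1\cdots X_m)^{1/d}\big].$$
By continuity this holds for every fixed positive $a$, which we now regard as a diagonal matrix.

We have $X_0=\langle u,au\rangle$, where $u$ is the first column of $U_2$. By the Gram–Schmidt procedure, the conditional expectation of $(X_0\cdots X_m)^{1/d}$ given $u$ is a constant multiple of
$$\nu(u)^\beta:=\mathbb E\,\big\|a^{1/2}u\wedge a^{1/2}g_1\wedge\dots\wedge a^{1/2}g_m\big\|^\beta ,$$
where the $g_j$ are independent standard Gaussian vectors. We shall use only that $\nu$ is a non-zero seminorm, so all estimates are uniform in $m$. Thus, for real $\ell$,
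$$\mathbb EX_m^{-\ell/d}=\frac{M(m+\ell)}{M(m)},\qquad M(x)=\int\langle u,au\rangle^{-(x+1)/d}\,\nu(u)^\beta\,du . \tag{B.1}$$
The function $M$ is log-convex.

For $-1<x<N$, integrate $\tau^{(x+1)/d-1}e^{-|g|^2-\tau\langle g,ag\rangle}\nu(g)^\beta$ over $\tau>0$ and over all vectors $g$. Doing this once in polar and once in Cartesian coordinates gives
$$\mathrm B\Big(\frac{x+1}d,\frac{N-x}d\Big)M(x)=c\int_0^\infty\tau^{(x+1)/d-1}\prod_i(1+\tau a_i)^{-1/d}\,\Psi(\tau)\,d\tau . \tag{B.2}$$
Here $\mathrm B$ is the Beta function and $c$ depends only on $N$ and $\beta$. Also $\Psi(\tau)=\mathbb E\,\nu((1+\tau a)^{-1/2}g)^\beta$ for a standard Gaussian vector $g$.

The Gaussian mean of the convex function $\nu^\beta$ increases with the covariance, and is homogeneous of degree $1/d$ in it. So for $\tau'\ge\tau\ge0$,
$$\min_i\Big(\frac{1+\tau a_i}{1+\tau'a_i}\Big)^{1/d}\le\frac{\Psi(\tau')}{\Psi(\tau)}\le1 . \tag{B.3}$$
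In particular, $-1/d\le\tau\Psi'/\Psi\le0$.

### B.2. Proof of Lemma 3.2

The first bound is trivial unless $m>x+5/\gamma$, so assume this. Put $x'=x+1/\gamma$ and $x''=x'+d$. Let $\langle\cdot\rangle$ be the average with respect to the normalised integrand of (B.2) at $x''$, and put $w=1/\tau$. Integration by parts and (B.3) give
$$(x'+1)\langle w\rangle\le\Big\langle\sum_i\frac{a_iw}{a_i+w}\Big\rangle+\langle w\rangle .$$
The sum is concave in $w$. Jensen's inequality therefore yields $\sum_ia_i/(a_i+\langle w\rangle)\ge x'$, that is,
$$\langle w\rangle\le r_{x'}^2\,\frac{N-x'}{x'} .$$

Using (B.2) at $x'$ and at $x''$, together with $x'\ge1/\gamma$ and $N-x''\ge2/\gamma$, we find
$$\frac{M(x''-d)}{M(x'')}=\langle w\rangle\frac{x'+1}{N-x''}\le r_{x'}^2\,\frac{x'+1}{x'}\,\frac{N-x'}{N-x''}\le r_x^2e^{2\gamma}.$$
By (B.1) and log-convexity,
$$\mathbb EX_m^{(m-x'')/d}=\frac{M(x'')}{M(m)}\le(r_x^2e^{2\gamma})^{(m-x'')/d}.$$
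Markov's inequality now bounds the first probability by $e^{-\gamma(m-x'')}\le e^{3-\gamma(m-x)}$.

For the second bound, apply the first to $(A^\dagger)^{-1}$ with its columns reversed. This matrix is bi-invariant. Its pivots are $1/X_{N-1-m}$ and its radii are $1/r_{N-x}$. ∎

### B.3. Proof of Lemma 3.3

Put $y=\log\tau$ and $Q(y)=\sum_i\log(1+e^ya_i)$, so that $Q'=x$ and $Q''=\kappa$. We have
$$\frac{dp_i}{dy}=p_i(1-p_i),\qquad \frac{d(p_i-p_j)}{dy}=(p_i-p_j)(1-p_i-p_j).$$
Since $v=\frac1{2N}\sum_{i,j}(p_i-p_j)^2$, it follows that
$$|d\log\kappa/dy|\le1,\qquad |d\log v/dy|\le2 .$$

The integral in (B.2) is $\int e^{(xy-Q(y))/d}\,e^{y/d}\Psi(e^y)\,dy$. At its saddle point $y_x$,
$$Q(y_x+u)-Q(y_x)-xu\ge\kappa(|u|-1+e^{-|u|}).$$
By (B.3), the factor $e^{y/d}\Psi(e^y)$ has logarithmic derivative in $[0,1/d]$. So Laplace's method applies whenever $\kappa\to\infty$, uniformly in $\nu$. It applies equally to the Beta integral, where $\kappa$ is replaced by $\kappa+v$. Dividing the two results gives
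$$M(x)=c\,(1+o(1))\Big(1+\frac v\kappa\Big)^{1/2}\Big(\frac{N\tau}x\Big)^{1/d}\Psi(\tau)\,e^{\mathcal S(x)/d},\qquad \mathcal S'(x)=-\log r_x^2 , \tag{B.4}$$
where $\tau,\kappa,v$ are evaluated at $x$.

We show that for $x=x_*+s/\delta$, locally uniformly in $s\in T$, three things hold:

- $\kappa\to\infty$;
- the factor in front of $e^{\mathcal S/d}$ is independent of $s$, up to a factor $1+o(1)$;
- $\log r_x^2=-s\delta+o(\delta)$.

*The bulk.* Under (4), at the reference point,
$$\delta^2\le\frac1\kappa\to0,\qquad \kappa^2\delta^2=\frac{\kappa v}{\kappa+v}\to\infty,\qquad \min(x_*,N-x_*)\ge\kappa .$$
So the $t_m$ fill $\mathbb R$, and a change of $x$ by $O(1/\delta)$ changes $y$ by $o(1)$. The quantities $x,\tau,\kappa,v,\Psi$, and also $v/(\kappa(\kappa+v))$, then change by factors $1+o(1)$. The three assertions follow from (2).

*The edge.* Here $\bar a=1$, and (5) says that $\max a_i=o(N\delta)$. This gives $N\delta\to\infty$. It also gives $\delta\to0$, because $N^2\delta^2\le N\max a_i$. From (1) one obtains the identity
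$$1-r_x^2=\frac{\tau}{(1+\tau)(N-x)}\sum_i\frac{(a_i-1)^2}{1+\tau a_i},\qquad \tau=\frac{x}{(N-x)r_x^2}. \tag{B.5}$$
For $x=O(1/\delta)$ it implies $r_x^2(1-r_x^2)=O(\delta)$. By continuity in $x$ we get $r_x\to1$, and so $\tau\sim x/N$. This step uses only $\delta\to0$ and $N\delta\to\infty$.

Under (5), moreover, $\tau\max a_i\to0$. Hence $\kappa\sim\kappa+v\sim x\to\infty$, and $\Psi(\tau)\sim\Psi(0)$ by (B.3). Finally, (B.5) gives $1-r_x^2\sim s\delta$. The three assertions follow.

In both cases, (B.4) gives
$$\frac{M(x_*+s/\delta)}{M(x_*+s'/\delta)}\to e^{(s^2-s'^2)/2d}.$$
Together with (B.1), this is (G1).

For (G2), apply Lemma 3.2 with $\gamma=\Lambda\delta$ and $x=x_*\pm(K+5\Lambda+1)/\delta$. At the edge the second inequality of (G2) is trivial, since $t_m\ge0$. ∎
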